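\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\MM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\Maj}{\mathfrak M}
\newcommand{\cb}{\mathfrak b}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ave}[1]{\left\langle#1\right\rangle_Q}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\wh}{\widehat}

\begin{document}
\title{Linear statistics of low-lying zeros beyond the Gaussian range}
\author{Claude}
\date{Autonomous unpublished manuscript}

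\begin{abstract}
We study linear statistics of the zeros near the central point, in the family
of all primitive Dirichlet $L$--functions with conductor of size $Q$. We prove
unconditionally that the mean agrees with the unitary prediction for Fourier
support in $(-16/7,16/7)$. The previous limit was $2+50/1093$. Using the
zero-free half-plane $\Re s>7/8$, we prove that for every $r$ the $r$th moment
agrees with that of the unitary group for support in $(-16/(7r),16/(7r))$.
This passes the point where the moments cease to be Gaussian. In particular,
no non-zero statistic with support in $(-1/7,1/7)$ is asymptotically normal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be a primitive Dirichlet character with conductor of size $Q$, and
write the non-trivial zeros of $L(s,\chi)$ as $\frac12+i\gamma_{\chi,j}$. In
the absence of the Generalised Riemann Hypothesis (GRH) the $\gamma_{\chi,j}$
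need not be real. For an even test function $f$ put
$$
W_f(\chi)=\sum_j f(x_{\chi,j}),\qquad
x_{\chi,j}=\frac{\log Q}{2\pi}\gamma_{\chi,j}.
$$
Fix a non-zero smooth function $w\ge0$ supported in $[1,2]$. We average over
primitive characters by
$$
\ave{F}=\frac1{\mathcal N}\sum_q w\Big(\frac qQ\Big)\sumstar_{\chi\bmod q}F(\chi),
$$
where $\mathcal N\asymp Q^2$ is chosen so that $\ave1=1$.

According to Katz and Sarnak \cite{KS}, $W_f$ should be distributed like the
corresponding statistic $Z_f$ of the eigenangles of a large random unitary
matrix. For the characters of one prime modulus, Hughes and Rudnick \cite{HR}
confirmed this for the $r$th moment when $\supp\wh f\subset(-2/r,2/r)$. In that
range both moments are Gaussian, and only diagonal terms contribute. They
conjectured that the agreement continues beyond it, where the moments of $Z_f$
are not Gaussian.

Even for the mean, GRH by itself does not give support past $2$. Fiorilli and
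Miller \cite{FM} went further under stronger hypotheses on primes in
progressions. With the average over the modulus, Drappeau, Pratt and
Radziwi\l\l\ \cite{DPR} reached $2+50/1093=2.0457\ldots$ unconditionally. Their
paper is the closest to this one. In \S\ref{s:mean} we prove, also
unconditionally, that
$$
\ave{W_f}\to\int_{-\infty}^\infty f(x)\,dx
\qquad\text{if }\ \supp\wh f\subset\big(-\tfrac{16}7,\tfrac{16}7\big).
$$

For the higher moments we use the statement
\begin{equation}\tag{Z}\label{Z}
\text{no Dirichlet $L$--function has a zero with }\Re s>7/8 .
\end{equation}
This follows from GRH, and it is proved in the recent preprint \cite{OAI}. We
keep it visible as a hypothesis, and use it only in Lemma~\ref{l:major}. In
\S\S\ref{s:moments},\ref{s:rmt} we show that under \eqref{Z}, for every $r$,
$$
\lim_{Q\to\infty}\ave{W_f^r}=\lim_{N\to\infty}\E\{Z_f^r\}
\qquad\text{if }\ \supp\wh f\subset\big(-\tfrac{16}{7r},\tfrac{16}{7r}\big).
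$$
Thus the variance tends to $\int\min(1,|u|)\wh f(u)^2\,du$ for support in
$(-8/7,8/7)$, a range in which the kernel has levelled off. In
\S\ref{s:appl} we deduce that every non-zero $f$ with
$\supp\wh f\subset(-1/7,1/7)$ has a moment strictly smaller than the Gaussian
one. This establishes, for the averaged family, the non-normality predicted in
\cite{HR}. The average over the modulus is essential to our method, and we
prove nothing new for a single modulus.

Off-diagonal terms in the correlations of these zeros were computed under GRH
by \"Ozl\"uk \cite{Oz}, by Chandee, Lee, Liu and Radziwi\l\l\ \cite{CLLR} and by
Chandee and Lee \cite{CL}. The last two papers use the asymptotic large sieve
of \cite{CIS}. All three include a further average over the height of the
zeros. That average removes the terms $\chi(n)\bar\chi(m)$ with $n$ much larger
than $m$, and so permits larger support, but it loses the position of the
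zeros relative to the point $1/2$.

Those unbalanced terms are our main concern, and are treated in
\S\ref{s:long}. As in \cite{DPR}, we use the dispersion method of Fouvry
\cite{Fo} and of Bombieri, Friedlander and Iwaniec \cite{BFI}, with the
spectral theory of Deshouillers and Iwaniec \cite{DI}. The gain has three
sources. First, we write the orthogonality relation in terms of Ramanujan
sums, so that no characters of small conductor have to be subtracted. Second,
common factors in the dispersion, which are handled in \cite{Dr,DPR} through a
nebentypus at the cost of a power, are absorbed without loss by using general
cusps of $\Gamma_0(q)$. Third, our sequences are sparse, which lets Weil's
bound offset the exceptional eigenvalues. Pascadi \cite{Pa} has remarked that
sparseness helps in this way, and that better large sieve inequalities for
exceptional forms should enlarge the range in \cite{DPR}.

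Finally, in \S\ref{s:appl} we deduce under GRH that at least $9/16$ of the
central values are non-zero, and that a positive proportion of the
$L$--functions have a scaled zero below $7/32+\eps$. The corresponding numbers
are $0.5111\ldots$ in \cite{DPR} and, for the lowest zero in the family, $1/4$
in \cite{HR}.

We write $e(x)=e^{2\pi ix}$, $\wh f(u)=\int f(x)e(-xu)\,dx$, $\LL=\log Q$ and
$x_+=\max(x,0)$. The Ramanujan sum is $R_c(h)=\sum^*_{b\bmod c}e(bh/c)$. The
letter $\eps$ denotes an arbitrarily small positive number, and $\eta$ a
sufficiently small one. Both may change from line to line.

\section{The scaled level density $W_f$}

\subsection{The explicit formula}

\begin{defn}
A test function $f$ is admissible if it is real and even, and $\wh f$ is smooth
and compactly supported.
\end{defn}

For such $f$, and $\chi$ primitive with conductor in $[Q,2Q]$, the explicit
formula (see \cite[\S2]{HR}) reads
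\begin{equation}\label{explicit}
\begin{gathered}
W_f(\chi)=\wh f(0)-S_f(\chi)-S_f(\bar\chi)+O(1/\LL),\\
S_f(\chi)=\frac1\LL\sum_n\frac{\Lambda(n)\chi(n)}{\sqrt n}
\wh f\Big(\frac{\log n}\LL\Big).
\end{gathered}
\end{equation}

\subsection{Products of sums over primes}\label{s:setup}

Fix $0<\kappa\le10^{-3}$ and disjoint finite sets $I,J$. For $i\in I\cup J$ fix
a real function $\Phi_i\in C_c^\infty(0,\infty)$, and let
$\alpha_i=\max\supp\Phi_i$. We assume that
\begin{equation}\label{alpha}
\sum_i\alpha_i\le\tfrac{16}7-2\kappa,\qquad
\text{and every }\alpha_i<2\text{ if }|I\cup J|\ge2 .
\end{equation}
Put
$$
P_i(\chi)=\frac1\LL\sum_p\frac{\chi(p)\log p}{\sqrt p}\,
\Phi_i\Big(\frac{\log p}\LL\Big).
$$
All the primes here exceed some $z$ which is a fixed positive power of $Q$.
Write $\prod_{I}P_i(\chi)=\sum a(n)\chi(n)$ and
$\prod_JP_j(\chi)=\sum b(m)\chi(m)$. Then $a(n),b(n)\ll n^{-1/2}$, and both
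sequences have bounded $\ell^2$ norm. We wish to evaluate
$$
\MM=\sum_qw\Big(\frac qQ\Big)\sumstar_{\chi\bmod q}\
\prod_{i\in I}P_i(\chi)\prod_{j\in J}P_j(\bar\chi).
$$

If there are at least two indices, they can be divided into two groups, each
with $\sum\alpha_i<2$. Indeed, if some $\alpha_i\ge2/7$, take that index as one
group. Otherwise collect indices until their sum first reaches $2/7$, or until
none is left. The Cauchy--Schwarz inequality and the large sieve now give, for
$F\le2Q$,
\begin{equation}\label{meanvalue}
\sum_{q\le F}\ \sumstar_{\psi\bmod q}\ \prod_i\big(1+|P_i(\psi)|\big)
\ll Q^\eps\big(F^2+FQ^{1-\eta}+Q^{8/7}\big).
\end{equation}
For a single index, \eqref{meanvalue} follows by partial summation from
Vaughan's bound \cite[Ch.~28]{Da}
$$
\sum_{q\le F}\ \sumstar_{\psi\bmod q}\max_{y\le x}
\Big|\sum_{n\le y}\Lambda(n)\psi(n)\Big|
\ll(x+x^{5/6}F+x^{1/2}F^2)\log^4(xF).
$$

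\subsection{Averaging over the characters}

If $(mn,q)=1$ then $\sum^*_{\chi\bmod q}\chi(n)\bar\chi(m)=\Delta_q(n-m)$,
where $\Delta_q(h)=\sum_{d\mid(q,h)}\mu(q/d)\varphi(d)$. Define
$$
w^*(t)=t\sum_{k\ge1}\mu(k)w(kt),\qquad
\DD_g(h)=\sum_{d\mid h,\ g\mid d}w^*\Big(\frac dQ\Big).
$$
The function $w^*$ vanishes for $t>2$, and its $j$th derivative is
$O_j(t^{-j})$. In particular $\DD_g(h)\ll|h|^\eps$ for $h\ne0$. From
$\varphi(d)/d=\sum_{g\mid d}\mu(g)/g$ and
$1_{d\mid h}=d^{-1}\sum_{c\mid d}R_c(h)$ we get
\begin{gather}
\sum_qw\Big(\frac qQ\Big)\Delta_q(h)=Q\sum_g\frac{\mu(g)}g\DD_g(h),\label{kernel}\\
Q\DD_g(h)=\sum_cw\Big(\frac{[g,c]}Q\Big)R_c(h).\label{raman}
\end{gather}
Since $w$ is arbitrary, it follows that
$\Delta_q(h)=\sum_{[g,c]=q}\mu(g)R_c(h)/g$.

\begin{lem}\label{l:reduce}
For each fixed $\eta_0>0$ there is $\eta>0$ such that
$$
\MM=Q\sum_{g\le Q^{\eta_0}}\frac{\mu(g)}g\sum_{n,m}a(n)b(m)\DD_g(n-m)
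+O(Q^{2-\eta}).
$$
\end{lem}

\begin{proof}
Write both sides as sums over $g,c,n,m$, with $q=[g,c]$. They differ by the
terms with $g>Q^{\eta_0}$, $(q,mn)=1$, and those with $g\le Q^{\eta_0}$,
$(q,mn)>1$. In these terms we insert
$$
R_c(n-m)=\frac1{\varphi(c)}\sum_{\chi\bmod c}G(\chi,n)\overline{G(\chi,m)},
\qquad G(\chi,n)=\sum_{b\bmod c}\chi(b)e\Big(\frac{bn}c\Big).
$$
Let $\chi$ be induced by the primitive character $\psi$ modulo $q^*$. The
evaluation of Gauss sums \cite[Lemma 3.1.3]{Mi} gives
\begin{equation}\label{gauss}
G(\chi,n)\ll c^\eps\sqrt{q^*}\,(n,c/q^*).
\end{equation}
Put $k=q/q^*$. As $1/g\le c/q$, the coefficient of $a(n)b(m)$ is
$\ll Q^\eps(n,k)(m,k)/k$. Hence the terms with $q^*\le Q^{1/3}$ contribute
$O(Q^{2/3+8/7+\eps})$, by trivial estimation.

For larger $q^*$, fix $q,g,c,\psi$. Fix also which of the prime variables
divide $q$, and their values. There are $O(1)$ ways to do this, since the
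primes exceed $z$. Let $n_1,m_1$ be the resulting factors of $n,m$. Then
$G(\chi,n)=\bar\psi(n/n_1)G(\chi,n_1)$, and likewise for $m$. Summing over the
other primes therefore gives
$$
\ll Q^\eps\,\frac{q^*}{gc}\,\frac{(n_1,k)(m_1,k)}{\sqrt{n_1m_1}}
\prod_i\big(1+|P_i(\psi)|\big).
$$
The factor before the product is $O(Q^\eps)$, and each $\psi$ belongs to
$O(Q^{1+\eps}/q^*)$ triples $q,g,c$. By \eqref{meanvalue}, the range
$Q^{1/3}<q^*\le Q^{1-\eta_1}$ is acceptable for any fixed $\eta_1>0$. If
$q^*>Q^{1-\eta_1}$ and $\eta_1$ is small, then $k<z$, and the factor is
$O(Q^\eps(Q^{-\eta_0}+z^{-1/2}))$. This range contributes
$O(Q^{2+\eta_1+\eps}(Q^{-\eta_0}+z^{-1/2}))$, which is acceptable for small
$\eta_1$.
\end{proof}

\section{Long sums over primes}\label{s:long}

\begin{prop}\label{p:long}
If $a(n)=0$ for $n<Q^{2-1/2000}$, then $\MM\ll Q^{2-\eta}$.
\end{prop}

In this section all parameters are at most $Q^{O(1)}$. A \emph{smooth weight}
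is a function supported where its variables are $\asymp1$, whose derivatives of
order $j$ are $O_j(Q^{\eps(j+1)})$. We suppose that
\begin{equation}\label{ranges}
x=Q^2Y,\qquad Y\ge Q^{-1/1000},\qquad M\ge1,\qquad YM\le Q^{2/7-\kappa},
\end{equation}
so that $M\le Q^{0.29}$. The sequences $\xi_t,\beta_n,\omega_m$ are
$O(Q^\eps)$ and are supported on $t\asymp T$, $n\asymp N$, $m\asymp M$. We also
suppose that $\omega_m=0$ unless $(m,g)=1$.

\begin{lem}\label{l:I}
Let $x=TN_1N_2$ with $T\le Q^{20/21}$ and $N_1\ge\max(N_2,x^{1/4})$. For smooth
weights $V_1,V_2$ and $g\le Q^\eta$,
$$
\sum_{t,n_1,n_2,m}\xi_t\omega_mV_1\Big(\frac{n_1}{N_1}\Big)
V_2\Big(\frac{n_2}{N_2}\Big)\DD_g(tn_1n_2-m)\ll Q^{1-\eta}\sqrt{xM}.
$$
\end{lem}

\begin{lem}\label{l:II}
Let $x=TN$ with $\max(1,Y)Q^{\kappa/2}\le N\le x^{1/4}$. Then
$$
\sum_{t,n,m}\xi_t\beta_n\omega_m\DD_g(tn-m)\ll Q^{1-\eta}\sqrt{xM}.
$$
\end{lem}

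\begin{proof}[Proof of Proposition \ref{p:long}]
Apply Lemma~\ref{l:reduce} with $\eta_0$ small. Then $g<z$, so $(m,g)=1$
whenever $b(m)\ne0$. In each $P_i$ with $i\in I$, write the sum over primes as
a sum weighted by $\Lambda$, minus a sum over higher prime powers. Expand
$\Lambda$ by Heath-Brown's identity \cite{HB}, with the M\"obius variables at
most $Q^{1/5}$. Separate the variables in $\Phi_i$ by Fourier inversion, and
make smooth dyadic partitions.

We are left with $O(Q^\eps)$ sums, each with a factor $(xM)^{-1/2}$. In each,
$n$ is a product of boundedly many variables of sizes $N_i\ge1$, and
$x=\prod N_i$ satisfies \eqref{ranges}. If a prime power variable has size
above $x^{1/4}$, the trivial bound $x^{7/8}MQ^\eps$ suffices. Otherwise every
variable of size above $x^{1/4}$ carries a smooth weight.

Put $N_0=\max(1,Y)Q^{\kappa/2}$, so that $N_0^2\le x^{1/4}$. If some subproduct
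of the $N_i$ lies in $[N_0,x^{1/4}]$, use Lemma~\ref{l:II}. If not, the
$N_i\le x^{1/4}$ have product less than $N_0$, and there are between one and
three others. Call the largest two of these $N_1\ge N_2$, with $N_2=1$ if there
is only one. The remaining variables have product
$T\le N_0^{2/3}x^{1/3}\le Q^{20/21}$, and Lemma~\ref{l:I} applies.
\end{proof}

\subsection{Sums of Kloosterman sums}

For the rest of this section $q$ denotes the level of $\Gamma_0(q)$. We use
the normalisations of \cite{DI} for the Kloosterman sums
$S_{\mathfrak a\cb}$ and the Fourier coefficients $\rho_{F\cb}$, with the
identity as the scaling matrix at $\infty$. If the cusp $\cb$ is equivalent to
a reduced fraction with denominator $q'\mid q$, put $q_\cb=q/(q',q/q')$. Let
$(u_j)$ and $(v_l)$ be supported on $|j|\asymp J$ and $|l|\asymp L$, each on
integers of one sign. For $X\ge1$ put
$$
E_\cb(u;X)=\sum_FX^{2\theta_F}\Big|\sum_ju_j\rho_{F\cb}(j)\Big|^2 .
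$$
Here $F$ runs over an orthonormal basis of the Maass cusp forms with
eigenvalues $\frac14-\theta_F^2<\frac14$. By Kim and Sarnak \cite{Kim},
$0<\theta_F\le\theta:=7/64$. We quote four estimates.

(i) Kuznetsov's formula and the spectral large sieve
\cite[Theorems 1, 2 and Lemma 7.1]{DI} give, for a smooth weight $V$ and any
$X,X_1,X_2\ge1$,
\begin{multline}\label{K1}
\sum_{j,l}u_j\bar v_l\sum_\gamma\frac{S_{\infty\cb}(l,j;\gamma)}\gamma
V\Big(\frac{\sqrt{X|jl|}}\gamma\Big)
\ll Q^\eps\Big(1+\frac X{X_1X_2}\Big)^\theta\\
\times\Big\{\Big(1+\frac J{q_\cb}\Big)\|u\|_2^2+E_\cb(u;X_1)\Big\}^{1/2}
\Big\{\Big(1+\frac Lq\Big)\|v\|_2^2+E_\infty(v;X_2)\Big\}^{1/2}.
\end{multline}
(An exceptional form occurs with weight $O(Q^\eps X^{\theta_F})$.)

(ii) By \cite[Theorems 2 and 5]{DI},
\begin{equation}\label{K2}
E_\cb(u;X)\ll Q^\eps(1+J/q_\cb)\|u\|_2^2\qquad\text{for }X\ll\max(1,q_\cb/J).
\end{equation}

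(iii) If $v_l=V(|l|/L)$ for a smooth weight $V$, then \cite[Theorem 7]{DI} and
partial summation give
\begin{equation}\label{K3}
\sum_{q\ll q_0}E_\infty(v;X)\ll Q^\eps(q_0+L)L\qquad\text{for }X\ll\max(1,q_0^2/L).
\end{equation}

(iv) Let $b_{n,r,s}$ be supported on $0<|n|\le N$, $r\asymp R$, $s\asymp S$.
By \cite[Theorem 12]{DI}, with the correction recorded in \cite[\S3]{DPR},
\begin{equation}\label{K4}
\sum_{n,r,s}b_{n,r,s}\sum_{(rd,sc)=1}V\Big(\frac cC,\frac dD\Big)
e\Big(\frac{n\overline{rd}}{sc}\Big)\ll Q^\eps\|b\|_2\,\mathcal I,
\end{equation}
where $\mathcal I^2=CS(RS+N)(C+DR)+C^2DS\sqrt{(RS+N)R}+D^2NR$.

For sparse sequences we supplement \eqref{K2} by a standard use of Weil's
bound.

\begin{lem}\label{l:sparse}
$\displaystyle E_\cb(u;X)\ll\|u\|_2^2+
\frac{(JX)^{1/2+\eps}}{q_\cb}\|u\|_1\sum_j|u_j|\,(j,q_\cb)^{1/2}$.
\end{lem}

\begin{proof}
By conjugation we may take $j>0$. Use the spectral form of Kuznetsov's formula
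\cite[Theorem 9.3]{Iw} at the cusps $\cb,\cb$, with
$h(t)=(X^{it}+X^{-it})^2e^{-t^2}$. This function is non-negative on the
spectrum, and $h(i\theta_F)\ge X^{2\theta_F}$. The diagonal term is
$O(\|u\|_2^2)$. Moving the contour in the Bessel transform to
$\Im t=-\frac14-\eps$ shows that $h^+(y)\ll(yX)^{1/2+2\eps}$. The moduli $c$
are multiples of $q_\cb$, and
$S_{\cb\cb}(j,j';c)\ll(j,c)^{1/2}c^{1/2+\eps}$ by
\cite[Lemmas 4.1 and 4.2]{Dr}. Summing over $c,j,j'$ gives the result.
\end{proof}

\subsection{Two smooth variables: proof of Lemma \ref{l:I}}

Apply Poisson summation in $n_1$. By \eqref{raman}, the mean value of
$\DD_g(tn_1n_2-m)$ over $n_1\in\Z$ is
$\ll Q^{-1}\sum_{c\mid tn_2}|R_c(m)|\ll MQ^{\eps-1}$. So the zero frequency
contributes $O(xM^2Q^{\eps-1})$, which is acceptable.

For the other frequencies we open $\DD_g$. Given the divisor $d$, put
$\delta_1=(t,d)$ and $\delta_2=(n_2,d/\delta_1)$. There are no solutions unless
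$\delta_1\delta_2\mid m$. Write $t=\delta_1t'$, $n_2=\delta_2n'$,
$d=\delta_1\delta_2d'$ and $m=\delta_1\delta_2m'$. Then $g\mid d'$ and
$(t'n',d')=1$. Localise $d'$ smoothly to $d'\asymp D\ll Q/\delta_2$. The
non-zero frequencies are
$$
\sum_{0<|k|\le K}e\Big(\frac{km'\,\overline{t'n'}}{d'}\Big)
\int V_1\Big(\frac{\tau d'}{N_1}\Big)e(-k\tau)\,d\tau,
\qquad K=\frac{Q^\eps D}{N_1},
$$
up to a negligible error, and $\tau\asymp N_1/D$.

Apply \eqref{K4} with $(n,r,s,c,d)$ taken as $(km',t',g,d'/g,n')$. Here
$\|b\|_2^2\ll Q^\eps TKM/(\delta_1^2\delta_2)$. For fixed
$\delta_1,\delta_2,D$, the square of the sum is
\begin{multline*}
\ll Q^\eps g^{O(1)}\frac{N_1TM}{\delta_1^2\delta_2}
\Big\{(T+KM)\Big(D+\frac{N_2T}{\delta_2}+\frac{DN_2}{\delta_2}\Big)
+\frac{N_2^2MT}{\delta_2^2N_1}\Big\}\\
\ll Q^\eps g^{O(1)}\frac{xM}{(\delta_1\delta_2)^2}\big\{(T+KM)Q+MT\big\}.
\end{multline*}
Since $KM\ll Q^{0.81}$, the last bracket is $O(Q^{41/21})$. Take square roots
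and sum over $\delta_1,\delta_2,D$. \qed

\subsection{An identity at general cusps}

Let $n_1,n_2,\delta$ be positive integers with $(\delta,n_1n_2)=1$. Put
$\nu=(n_1,n_2)$ and $n_i=\nu s_i$. Let $m_1,m_2,h_0$ be integers with
$s_1m_2-s_2m_1=\delta h_0$. For $c\ge1$ with $(c,n_2)=1$, and $(d,n_1c)=1$, the
system
\begin{equation}\label{system}
tn_1=m_1+\delta d\rho,\qquad tn_2=m_2+\delta c\rho'
\end{equation}
has integer solutions $t,\rho,\rho'$, by the Chinese remainder theorem, and
$\rho$ is unique modulo $n_1c$. Since $d$ and $\rho$ occur only through their
product, $d\rho\equiv\rho_1\pmod{n_1c}$ for some $\rho_1$ independent of $d$.

\begin{lem}\label{l:cusps}
Let $\cb$ run over the $\varphi(\nu)$ cusps of $\Gamma_0(n_1n_2)$ with
denominator $n_1$. There are real numbers $\vartheta_\cb$, independent of
$c,k,l$, such that
$$
\sumstar_{d\bmod n_1c}e\Big(\frac{k\rho+ld}{n_1c}\Big)
=\sum_\cb e(k\vartheta_\cb)\,S_{\infty\cb}\big(l,kh_0;n_1c\sqrt{s_2}\big).
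$$
Every modulus for the pair $\infty,\cb$ has the form $n_1c\sqrt{s_2}$ with
$(c,n_2)=1$, and $q_\cb=\nu s_1s_2$.
\end{lem}

\begin{proof}
The finite points in the orbits of these cusps are exactly the reduced
fractions $d/(n_1c)$ with $(c,n_2)=1$. Each cusp has width $s_2$. Solutions of
\eqref{system} correspond to matrices
$$
\Xi=\begin{pmatrix}d&\rho'\\ n_1c&n_2\rho\end{pmatrix}
\quad\text{with}\quad\det\Xi=\nu h_0,\quad\delta d\rho\equiv-m_1\pmod{n_1}.
$$
Left multiplication by $\Gamma_0(n_1n_2)$ preserves the shape of $\Xi$, its
determinant, and $d\rho$ modulo $n_1$. It therefore permutes the solutions.

Fix a representative $d_0/(n_1c_0)$ of $\cb$ and a solution $\Xi_0$ belonging
to it. A scaling matrix $\sigma_\cb$ has first column
$\sqrt{s_2}\,(d_0,n_1c_0)^{\mathsf T}$. Hence, for some real $y$,
$$
\Xi_0=\sigma_\cb\begin{pmatrix}1/\sqrt{s_2}&y\\0&\nu h_0\sqrt{s_2}\end{pmatrix}.
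$$
Let $\Theta\in\Gamma_0(n_1n_2)$ and
$\Theta\sigma_\cb=\left(\begin{smallmatrix}A&*\\ \gamma&A'\end{smallmatrix}\right)$
with $\gamma>0$. Reading off the entries of $\Xi=\Theta\Xi_0$ gives
$$
\gamma=n_1c\sqrt{s_2},\qquad\frac d{n_1c}=\frac A\gamma,\qquad
\frac\rho{n_1c}=\frac{h_0A'}\gamma+\frac{y\sqrt{s_2}}{n_2}.
$$
The double cosets defining $S_{\infty\cb}$ correspond to the points of the
orbit modulo $1$. The identity follows, with $\vartheta_\cb=y\sqrt{s_2}/n_2$.
\end{proof}

\subsection{Bilinear sums: proof of Lemma \ref{l:II}}

Let $V\ge0$ be a fixed smooth weight with $V(t/T)\ge1$ on the support of
$\xi_t$. By Cauchy--Schwarz it is enough to show that
\begin{equation}\label{goal}
\sum_tV\Big(\frac tT\Big)\Big|\sum_{n,m}\beta_n\omega_m\DD_g(tn-m)\Big|^2
\ll Q^{2-\eta}NM.
\end{equation}
We say that a contribution has \emph{relative size} $\mathcal R$ if it is
$O(\mathcal RQ^{2+\eps}NM)$.

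Expand the square, with variables $n,m,n',m'$, and put $h=nm'-n'm$. By trivial
estimation, the terms with $h=0$ have relative size $Y/N\le Q^{-\kappa/2}$.
Those with $(n,n')>Q^{2/7}$ have relative size $YMQ^{-2/7}\le Q^{-\kappa}$. In
the remaining terms we apply Poisson summation in $t$.

\subsubsection*{The zero frequency}
We need the mean value of $\DD_g(tn-m)\DD_g(tn'-m')$ over $t\in\Z$. Open the
second factor, and use \eqref{raman} for the first. The condition
$d\mid tn'-m'$ forces $\delta=(n',d)$ to divide $m'$, and confines $t$ to a
class $t_0$ modulo $d/\delta$. On this class $R_c(tn-m)$ has mean
$R_c(t_0n-m)$ if $c\mid nd/\delta$, and mean zero otherwise. The identity
$$
\frac{n'}\delta(t_0n-m)=\frac{n(t_0n'-m')}\delta+\frac h\delta
$$
shows that $(c,t_0n-m)$ divides $h$ in the first case. So
$|R_c(t_0n-m)|\le(n,h)(d,h)$, and the mean value is
$\ll Q^{\eps-1}(n,n'm)(n',m')$. The zero frequency thus has relative size
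$YM/Q$.

\subsubsection*{Reduction to complete sums}
Open both factors, with divisors $d_1\mid tn-m$ and $d_2\mid tn'-m'$. Put
$\delta_1=(n,d_1)$ and $\delta_2=(n',d_2)$, which must divide $m$ and $m'$
respectively. Write
\begin{gather*}
n=\delta_1n_1,\quad m=\delta_1m_1,\quad d_1=\delta_1\delta d,\\
n'=\delta_2n_2,\quad m'=\delta_2m_2,\quad d_2=\delta_2\delta c,
\end{gather*}
with $(c,d)=1$. Then $(n_1,\delta d)=(n_2,\delta c)=1$. Since $(mm',g)=1$, the
conditions $g\mid d_1$, $g\mid d_2$ say exactly that $g\mid\delta$. The two
congruences on $t$ are compatible when $s_1m_2-s_2m_1=\delta h_0$ for an integer
$h_0$, which is non-zero. We are therefore in the situation of \eqref{system}.

Fix $\delta_1,\delta_2$, and put $N_i=N/\delta_i$, $M_i=M/\delta_i$ and
$q_0=N_1N_2$. Localise dyadically to $\delta\asymp\Delta$ and $\nu\asymp B$,
where $B\ll Q^{2/7}$. Localise smoothly to $c\asymp C$ and $d\asymp D$. By
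symmetry we may assume $C\le D$. The $k$th frequency is
$$
e\Big(\frac{k\rho}{n_1c}+\frac{km_1}{n_1\delta cd}\Big)
\int V\Big(\frac{\tau\delta cd}T\Big)e(-k\tau)\,d\tau .
$$
Here $\tau\asymp T/(\Delta CD)$, and we may restrict to
$$
0<|k|\le K=Q^\eps\Delta CD/T\ll Q^\eps N/Y .
$$
The second term in the exponential is $O(Q^\eps M/x)$. Deleting it causes an
error of relative size $NM^2/x$, which is acceptable.

Now fix $\tau$ and apply Poisson summation in $d$ modulo $n_1c$. This produces
the sums of Lemma~\ref{l:cusps}, multiplied by $D/(n_1c)$ and by a smooth
function of $c$ and $l$. We may restrict to $|l|\le Q^\eps N_1C/D$.

For $l=0$ the complete sum is $R_{n_1c}(k\rho_1)$. Since
$n_2\rho_1\equiv\nu h_0\pmod c$, its modulus is at most $(k,n_1c)\,n_1(h,c)$.
These terms give $O(Q^{1+\eps})$ for each $n,m,n',m'$. Their relative size is
$NM/Q$, which is acceptable.

\subsubsection*{The spectral estimate}
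For $l\ne0$ apply Lemma~\ref{l:cusps}, and put $j=kh_0$. Localise to
$|j|\asymp J$, and smoothly to $|l|\asymp L$, with fixed signs. Let $\iota$
stand for the quadruple $(\delta,n_1,n_2,\cb)$. Separate $c$ and $l$ by Mellin
inversion, and express the power of $c$ through $\sqrt{|jl|}/\gamma$, where
$\gamma=n_1c\sqrt{s_2}$. The Mellin transforms depend on $\iota$. However, they
are uniformly $O(Q^\eps)$, and negligible beyond height $Q^\eps$. So it suffices
to bound
\begin{equation}\label{tobound}
\frac T{\Delta CD}\,D\sqrt{\frac{N_2}B}\ \sum_\iota|\mathcal K_\iota|,
\end{equation}
where $\mathcal K_\iota$ is a sum of the form \eqref{K1} of level $n_1n_2$. In
it
$$
X=\frac{N_1^2C^2N_2}{BJL},\qquad q_\cb\asymp\frac{q_0}B,\qquad
J\ll\frac{KNM}{\delta_1\delta_2\Delta B},
$$
so that $X\gg Q^{-\eps}x/M$ and $J/q_\cb\ll Q^\eps M/Y$. The sequence $v$ is
as in (iii) and is independent of $\iota$. The sequence $u$ satisfies
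$u_j\ll Q^\eps r_\iota(j)$, where $r_\iota(j)$ counts the triples $k,m_1,m_2$
with $kh_0=j$.

Given $h_0$, the variable $m_1$ is determined modulo $s_1$, and it determines
$m_2$. Hence
$$
r_\iota(j)\ll Q^\eps(1+MB/N),\qquad\sum_jr_\iota(j)\ll KM^2 .
$$
We also have
\begin{equation}\label{count}
\sum_\iota\sum_jr_\iota(j)\,(j,q_\cb)^{1/2}\ll Q^\eps KM_1M_2q_0 .
\end{equation}
To see this, note that
$$
(j,q_\cb)\le(k,\nu s_1s_2)\,(s_1m_2-s_2m_1,\nu)\,(m_1,s_1)\,(m_2,s_2).
$$
There are $O(Q^\eps)$ choices for $\delta$, which divides $s_1m_2-s_2m_1$, and
$O(B)$ choices for $\cb$. Summing in turn over $k,\nu,m_1,m_2$ and
$s_i\ll N_i/B$ proves \eqref{count}.

Choose
$$
X_1=\max\Big(1,\ \frac{q_0}{BJ},\ \frac{q_0^2}{B^2JK^2M^4}\Big),\qquad
X_2=\max\Big(1,\frac{q_0^2}L\Big).
$$
By \eqref{K2}, Lemma~\ref{l:sparse} and \eqref{count}, the first expression in
braces in \eqref{K1}, summed over $\iota$, is
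$$
\ll Q^\eps\Omega KM_1M_2q_0,\qquad\Omega=(1+M/Y)(1+MB/N).
$$
Each level arises from $O(Q^\eps\Delta B)$ values of $\iota$, and
$L\ll Q^\eps q_0$. So by \eqref{K3} the second expression in braces, summed over
$\iota$, is $O(Q^\eps\Delta Bq_0L)$. Moreover
$$
\frac X{X_1X_2}\ll\frac{C^2}{N_1N_2^2}\min\Big(1,\frac{BK^2M^4}{q_0}\Big)
\ll Q^\eps(\delta_1\delta_2)^2\Upsilon,
$$
where $\Upsilon=Q^2N^{-3}\min(1,Q^{2/7}M^4Y^{-2})$.

Apply Cauchy--Schwarz in $\iota$, and insert the value of $K$ and the bound
$L\ll Q^\eps N_1C/D$. The parameters $\Delta,C,D$ cancel, as does $B$ outside
$\Omega$. We find that \eqref{tobound} is
$$
\ll Q^\eps\big(\Omega TM_1M_2q_0^3\big)^{1/2}
(\delta_1\delta_2)^{2\theta}(1+\Upsilon)^\theta
=Q^\eps\,\frac{\sqrt{\Omega T}\,N^3M(1+\Upsilon)^\theta}
{(\delta_1\delta_2)^{2-2\theta}}.
$$
The sum over $\delta_1,\delta_2$ converges. The terms with $l\neq0$ therefore
have relative size
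$$
\mathcal R=(Y+M)^{1/2}\,\frac{N^{3/2}}Q
\Big(1+\frac{MQ^{2/7}}N\Big)^{1/2}(1+\Upsilon)^\theta .
$$

\subsubsection*{The exponents}
Since $\mathcal R$ increases with $N$, we may take $N=x^{1/4}$. Write $Y=Q^y$
and $M=Q^\lambda$.

If $\lambda\le y$, then $MQ^{2/7}\le N$. Put $y=\frac27-s$, so that
$s\ge\lambda+\kappa$. The exponent of $Q$ in $\mathcal R$ is at most
$$
\frac{7y}8-\frac14+\theta\Big(\frac{11}{14}-\frac{11y}4+4\lambda\Big)_+
=-\frac{7s}8+\theta\Big(\frac{11s}4+4\lambda\Big)\le-\frac{35\kappa}{256}.
$$
If $\lambda>y$, we use $\lambda\le\frac27-y$. The exponent is at most
$$
\frac17-\frac14-\frac y8+\frac12\Big(\frac1{14}-\frac{5y}4\Big)_+
+\theta\Big(\frac12-\frac{3y}4\Big),
$$
which is below $-1/100$ because $y\ge-1/1000$. This proves \eqref{goal}. \qed

\section{The expectation of $W_f$}\label{s:mean}

\begin{thm}\label{t:mean}
Let $f$ be admissible with $\supp\wh f\subset(-16/7,16/7)$. Then,
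unconditionally,
$$
\ave{W_f}=\int_{-\infty}^\infty f(x)\,dx+O\Big(\frac1{\log Q}\Big).
$$
\end{thm}

\begin{proof}
By \eqref{explicit} it suffices to show that $\ave{S_f}\ll Q^{-\eta}$. For
$1<n\le Q^3$, the bound $|\Delta_q(n-1)|\le\sum_{d\mid(q,n-1)}d$ gives
$\ave{\chi(n)}\ll Q^{\eps-1}$. This disposes of the higher prime powers, and of
all $n\le Q^{2-1/4000}$. After a smooth partition, what remains is a single sum
$P_i$ over primes exceeding $Q^{2-1/2000}$. Apply Proposition~\ref{p:long} with
$J$ empty.
\end{proof}

\section{The moments of $W_f$}\label{s:moments}

For a set $S$ of indices write $u(S)=\sum_{i\in S}u_i$. Put
$C(\emptyset)=1$, and for non-empty $E\subseteq I\cup J$ put
$$
C(E)=-\int_{u_i>0}\delta_0\big(u(E\cap I)-u(E\cap J)\big)
\sum_{S\subseteq E}(-1)^{|S|}\big(u(E\cap I)-1-u(S)\big)_+
\prod_{i\in E}\Phi_i(u_i)\,du_i,
$$
where $\delta_0$ is the Dirac mass. Define
\begin{equation}\label{limit}
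\mathfrak m(I,J)=\sum_\pi C(E_\pi)\prod_{(i,j)\in\pi}
\int_0^\infty u\,\Phi_i(u)\Phi_j(u)\,du .
\end{equation}
Here $\pi$ runs over the partial matchings between $I$ and $J$, and $E_\pi$ is
the set of unmatched indices. The perfect matchings give the Gaussian terms.

\begin{thm}\label{t:moments}
Assume \eqref{Z}. Let $r\ge2$, and let $f_1,\dots,f_r$ be admissible with
$\supp\wh f_i\subseteq[-\alpha_i,\alpha_i]$, where each $\alpha_i<2$ and
$\sum\alpha_i<16/7$. Then, with $\Phi_i=\wh f_i$ in \eqref{limit},
$$
\lim_{Q\to\infty}\ave{\prod_{i=1}^r\big(W_{f_i}-\wh f_i(0)\big)}
=(-1)^r\sum_{I\sqcup J=\{1,\dots,r\}}\mathfrak m(I,J).
$$
\end{thm}

The proof occupies the rest of this section. Its starting point, that an
average over Farey fractions behaves like an integral over the minor arcs, is
familiar from work on variances in progressions; see Harper and Soundararajan
\cite{HS}.

\subsection{Removing the small primes}

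For a sum $T_i(\chi)=\sum c_i(p^k)\chi(p^k)$ over prime powers
$p^k\le Q^{\alpha_i}$, put $\|T_i\|^2=\sum k^2|c_i(p^k)|^2$. The sum of
$\prod k_i^{-2}$ over the representations of an integer as $\prod p_i^{k_i}$ is
bounded in terms of the number of factors. So Cauchy--Schwarz and the large
sieve give
\begin{equation}\label{apriori}
\ave{\prod|T_i|^2}\ll\prod\|T_i\|^2\qquad\text{if }\sum\alpha_i\le2 .
\end{equation}
Dividing the indices into two groups as in \S\ref{s:setup}, we obtain
$\ave{\prod|T_i|}\ll\prod\|T_i\|$ under the hypotheses of the theorem.

Hence the error term in \eqref{explicit} is harmless. Also
$\|S_{f_i}-P_i\|^2\to\int_0^\infty u(\wh f_i-\Phi_i)^2du$, so we may replace
$\wh f_i$ by a smooth truncation vanishing near $0$. The truncation is removed
from \eqref{limit} by dominated convergence. By a partition of unity, it
remains to prove
\begin{equation}\label{want}
\MM/\mathcal N\to\mathfrak m(I,J)
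\end{equation}
in the setting of \S\ref{s:setup}, with each $\Phi_i$ supported in an interval
of length at most $\kappa/(2r)$.

By conjugation we may assume $\alpha(J)\le\alpha(I)$. If $\alpha(I)\ge2$, then
Proposition~\ref{p:long} applies. In that case $\mathfrak m(I,J)=0$, because
$u(I)>u(J)$ on the supports. So suppose $\alpha(I)<2$. Put
$$
X=Q^{\max(\alpha(I),3/2)},\qquad v=\alpha(J)\le\tfrac87-\kappa,\qquad Z=Q^\varpi,
$$
where $\varpi>0$ is small and will tend to $0$ after $Q\to\infty$. Let
$\cA(\vartheta)=\sum a(n)e(n\vartheta)$ and
$\cB(\vartheta)=\sum b(m)e(m\vartheta)$.

\subsection{The density of Farey fractions}

Let $V$ be an even function in $C_c^\infty(\R)$, equal to $1$ on $[-1,1]$. For
fixed $g$ and large $Q$,
\begin{equation}\label{circle}
\sum_{n,m}a(n)b(m)\DD_g(n-m)=\DD_g(0)\int_0^1\cA\bar\cB\,\omega\,d\vartheta,
\end{equation}
where $\omega(\vartheta)=\DD_g(0)^{-1}\sum_h\DD_g(h)V(h/X)e(-h\vartheta)$. Let
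$\Maj(P)$ be the union of the arcs $|\vartheta-b/c|\le P/(cQ)$ with $(b,c)=1$
and $c\le PX/Q$. For $P\le Z$ these arcs are disjoint.

\begin{lem}\label{l:farey}
For fixed $g$, the function $\omega$ is bounded. It is $1+o(1)$ outside
$\Maj(Z)$, and $o(1)$ on $\Maj(1/Z)$.
\end{lem}

\begin{proof}
Formula \eqref{raman} says that $Q\DD_g(h)$ is the sum of
$w(gc/Q)e(hb/(gc))$ over the points $b/(gc)$ modulo $1$ with $(b,c)=1$. In
particular $Q\DD_g(0)\sim\frac6{\pi^2}\frac{Q^2}g\int tw(t)\,dt$. By Poisson
summation, $Q\DD_g(0)\omega(\vartheta)/X$ is the sum of
$F(s,t)=w(s)\wh V(t/s)$ over the primitive vectors of the lattice
$$
\big\{\big(gc/Q,\ X(gc\vartheta-b)/Q\big):b,c\in\Z\big\}.
$$
This lattice has covolume $\mathfrak v=gX/Q^2$. Its shortest vector has length
$\lambda\ll\sqrt{\mathfrak v}=o(1)$, and $F$ vanishes there.

The sum of $F$ over any lattice with covolume $\mathfrak v$ and minimum
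$\lambda\le1$ is $\mathfrak v^{-1}\int F+O(1/\lambda)$. M\"obius inversion
therefore gives $\omega=1+O(\mathfrak v\lambda^{-1}\log(2/\lambda))$. Outside
$\Maj(Z)$ we have $\lambda\ge Z\mathfrak v/g$, so $\omega=1+o(1)$.

The other primitive vectors lie on lines parallel to the shortest one, at
distances $j\mathfrak v/\lambda$ from the origin with $j\ge1$. Hence
$$
\omega\ll\frac{\mathfrak v}\lambda\sum_{j\ge1}
\Big(1+\frac{j\mathfrak v}\lambda\Big)^{-2}\ll\min(1,\lambda/\mathfrak v).
$$
On $\Maj(1/Z)$ we have $\lambda\ll\mathfrak v/Z$.
\end{proof}

\subsection{The major arcs}

Write $\Phi_S$ for the convolution of the $\Phi_j$ with $j\in S$, and
$p_T=\prod_{j\in T}p_j$. For $c\le Q$ define
$$
b_c(y)=\frac1{\LL\sqrt y}\sum_{T\subsetneq J}\ \sum_{\substack{p_j\mid c\\ j\in T}}
\frac{R_c(p_T)}{p_T}\,\Phi_{J\setminus T}\Big(\frac{\log(y/p_T)}\LL\Big)
\prod_{j\in T}\frac{\log p_j}\LL\Phi_j\Big(\frac{\log p_j}\LL\Big).
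$$
This is the expected density of $b(m)R_c(m)$. Only $O(1)$ terms are non-zero,
so $y^kb_c^{(k)}(y)\ll_k1/(\LL\sqrt y)$. Also $b_c$ is supported in
$[Q^{v-\kappa},Q^v]$. Define $a_c$ from $I$ in the same way.

Let $V_1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
$$
b_c^\sharp(y)=b_c(y)V_1\Big(\frac y{cQZ^2}\Big),\qquad
\cB^\sharp(\vartheta)=\sum_{c\le Q}\frac1{\varphi(c)}
\sum_mR_c(m)b_c^\sharp(m)e(m\vartheta).
$$
By Poisson summation, $\cB^\sharp(\vartheta)$ is the sum of
$\wh{b_c^\sharp}(b/c-\vartheta)/\varphi(c)$ over reduced fractions $b/c$. Each
term is negligible for $|\vartheta-b/c|>1/(cQZ)$. So $\cB^\sharp$ is
negligible outside $\Maj(1/Z)$, and
$\|\cB^\sharp\|_2^2\ll\sum_{c\le Q}1/(\varphi(c)\LL)\ll1$.

\begin{lem}\label{l:major}
Under \eqref{Z}, $\displaystyle\int_{\Maj(Z)}|\cB-\cB^\sharp|^2\ll\varpi+o(1)$.
\end{lem}

\begin{proof}
Put $H=Z^2Q^{v-1}$. By the additive large sieve, the integral of $|\cB|^2$
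over the arcs with $c\asymp C$ is $\ll Z(C^2+Q^v)/(CQ)$. So the arcs with $c>H$
contribute $O(Z^2X/Q^2+1/Z)$, and $\cB^\sharp$ is negligible on them.

Let $c\le H$. Then
$$
\cB\Big(\frac bc+\beta\Big)=\frac1{\varphi(c)}\sum_{\chi\bmod c}\bar\chi(b)
\sum_mb(m)G(\chi,m)e(m\beta).
$$
Consider first $\sum_mb(m)G(\chi,m)m^{-1/2-it}$. Fix the set $T$ of indices
whose primes divide $c$, and fix these primes. By \eqref{gauss},
$G(\chi,p_T)/p_T\ll Q^\eps\sqrt c\,p_T^{-1/8}$. Each index $j\notin T$
contributes a factor
\begin{multline*}
\frac1\LL\sum_p\frac{\bar\chi(p)\log p}{p^{1+it}}\Phi_j\Big(\frac{\log p}\LL\Big)\\
=1_{\chi=\chi_0}\int\Phi_j(u)Q^{-itu}\,du
+O\big(Q^{-v_j/8+\eps}\log(2+|t|)\big),
\end{multline*}
where $v_j=\min\supp\Phi_j$. This follows from \eqref{Z} on moving the contour
to real part $7/8+\eps$.

Multiply out. The products of main terms add up to
$1_{\chi=\chi_0}\int b_c(y)y^{-1/2-it}dy$. Products containing both a main term
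and an error occur only for $\chi=\chi_0$, and are
$O(Q^\eps z^{-1/8}(1+|t|)^{-3})$. The remaining terms, including those with
$T=J$, are $O(\sqrt c\,Q^{-(v-\kappa)/8+\eps}(1+|t|)^\eps)$.

On a smooth dyadic range $y\asymp M\ll Q^v$, write the localised function
$\sqrt y\,e(\beta y)$ as $\sqrt M\int F(t)y^{-it}dt$. Integration by parts and
Plancherel's theorem give, respectively,
$$
F(t)\ll\frac{1+|t|}{1+M|\beta|},\qquad
\int|F(t)|(1+|t|)^\eps dt\ll(1+M|\beta|)^{1/2+\eps}.
$$
Use these for the two kinds of error in turn, and apply orthogonality in $b$.
The integral of $|\cB(b/c+\beta)-\wh{b_c}(-\beta)/\varphi(c)|^2$ over all the
arcs with $c\le H$ is then
$$
\ll Q^\eps z^{-1/4}+Q^\eps\sum_{c\le H}\frac Z{cQ}\,c\,Q^{v-(v-\kappa)/4}
\Big(1+\frac{ZQ^{v-1}}c\Big).
$$
The last term is $O(Z^3Q^{7v/4-2+\kappa/4+\eps})$. This is $o(1)$ for small
$\varpi$, since $v\le8/7-\kappa$.

Finally we replace $b_c$ by $b_c^\sharp$. The part of $b_c-b_c^\sharp$ with
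$y\le cQ/Z^2$ has Fourier transform $O(\sqrt{cQ}/Z)$. The rest has squared $L^2$
norm $O(\varpi/\LL)$. The total cost is
$\ll\sum_{c\le H}\varphi(c)^{-1}(1/Z+\varpi/\LL)\ll\varpi+o(1)$.
\end{proof}

Since
$(1-\omega)\cB-\cB^\sharp=(1-\omega)(\cB-\cB^\sharp)-\omega\cB^\sharp$, the two
lemmas give
\begin{equation}\label{twoterms}
\int_0^1\cA\bar\cB\,\omega=\int_0^1\cA\bar\cB-\int_0^1\cA\overline{\cB^\sharp}
+O(\sqrt\varpi)+o(1).
\end{equation}

\subsection{The main terms}

By the Prime Number Theorem, $\int\cA\bar\cB=\sum a(n)b(n)$ tends to the
contribution of the perfect matchings to \eqref{limit}.

In the second integral, replace the primes not dividing $c$ by their density.
The Prime Number Theorem with its classical error term gives
$$
\int_0^1\cA\overline{\cB^\sharp}
=\sum_c\frac1{\varphi(c)}\int a_c(y)b_c^\sharp(y)\,dy+o(1).
$$
(If all the primes of $n$ divide $c$, the term is negligible, since
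$|R_c(n)|/n\le1/Q$ on the support of $b_c^\sharp$.) Insert the definitions of
$a_c$ and $b_c$, with sets $T\subsetneq I$ and $T'\subsetneq J$.

At a cost of $O(1/z)$ we may discard repeated primes within $T$ or within
$T'$, and those $c$ divisible by the square of a prime above $z$. Only
squarefree $c$ then contribute, and
$R_c(p_T)/p_T=\mu(c)(-1)^{|T|}+O(1/z)$. With $\ell=[p_T,p_{T'}]$ and $y=Q^u$, the
sum over $c$ is
$$
\sum_{\ell\mid c}\frac{\mu(c)^2}{\varphi(c)}V_1\Big(\frac y{cQZ^2}\Big)
=\frac\LL\ell\Big\{\Big(u-1-\frac{\log\ell}\LL\Big)_++O(\varpi)\Big\}.
$$
The primes common to $T$ and $T'$ define a partial matching $\pi$. Each of them
cancels from $u-\log\ell/\LL$, and summing over it gives
$\int u\Phi_i\Phi_j\,du$. Let $S$ be the set of the other indices in
$T\cup T'$. The sum over the prime with index $i\in S$ becomes an integral
against $\Phi_i(u_i)\,du_i$, and the sign is $(-1)^{|S|}$. The sets $S$
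containing $E_\pi\cap I$ or $E_\pi\cap J$ do not arise, but these contribute
nothing to $C(E_\pi)$. Thus $-\int\cA\overline{\cB^\sharp}$ equals the
contribution of the imperfect matchings to \eqref{limit}, up to
$O(\varpi)+o(1)$.

Letting $\varpi\to0$ in \eqref{twoterms}, we see that the integral in
\eqref{circle} tends to $\mathfrak m(I,J)$ for each fixed $g$. The points
$b/(gc)$ with $gc\le2Q$ are $\gg g/Q^2$ apart. So the additive large sieve
gives, uniformly in $g$,
$$
Q\sum_{n,m}a(n)b(m)\DD_g(n-m)\ll Q^2/g+X,\qquad Q\DD_g(0)\ll Q^2/g .
$$
We may therefore sum over $g$ in Lemma~\ref{l:reduce}. Since
$\mathcal N=Q\sum_g\mu(g)\DD_g(0)/g$ by \eqref{kernel}, this proves
\eqref{want} and Theorem~\ref{t:moments}. \qed

\section{The random matrix model}\label{s:rmt}

Let $U$ be a Haar distributed $N\times N$ unitary matrix. The statistic used in
\cite{HR} to model $W_f$ is
$$
Z_f(U)=\frac1N\sum_{k\in\Z}\wh f\Big(\frac kN\Big)\Tr U^k .
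$$

\begin{thm}\label{t:rmt}
Under the hypotheses of Theorem~\ref{t:moments},
$$
\lim_{Q\to\infty}\ave{\prod_{i=1}^r\big(W_{f_i}-\wh f_i(0)\big)}
=\lim_{N\to\infty}\E\Big\{\prod_{i=1}^r\big(Z_{f_i}-\wh f_i(0)\big)\Big\}.
$$
In particular, the first $r$ moments of $W_f$ and $Z_f$ have the same limits if
$\supp\wh f\subset(-\frac{16}{7r},\frac{16}{7r})$.
\end{thm}

\begin{proof}
Let $k_i$ be positive integers, and put
$$
\Psi(\zeta)=\exp\Big(\sum_{i\in I}t_i\zeta^{k_i}-\sum_{j\in J}t_j\zeta^{-k_j}\Big).
$$
The identity of Geronimo--Case and Borodin--Okounkov \cite{GC,BO} states that
$$
\E\exp\Big(-\sum_It_i\Tr U^{k_i}-\sum_Jt_j\Tr U^{-k_j}\Big)
=\exp\Big(\sum_{\substack{i\in I,\ j\in J\\k_i=k_j}}k_it_it_j\Big)\det(1-K).
$$
Here $K(m,n)=\sum_{l\ge1}\Psi_{m+l}(1/\Psi)_{-n-l}$ for $m,n\ge N$, and
subscripts denote Laurent coefficients. We compare the coefficients of
$\prod_{I\cup J}t_i$.

By rotation invariance this coefficient vanishes unless $k(I)=k(J)$. In our
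range that forces $k(I)<8N/7$. Give $t_i$ the weight $k_i$ for $i\in I$, and
the other variables weight zero. Each monomial in an entry of $K$ has weight
greater than $N$. We may therefore replace $\det(1-K)$ by
$$
1-\Tr K=1-\sum_n(n-N)_+\Psi_n(1/\Psi)_{-n}.
$$
To extract $\prod_{i\in E}t_i$ from $\Tr K$, let $S\subseteq E$ consist of the
indices of $I$ taken from $1/\Psi$ and those of $J$ taken from $\Psi$. The sign
is $(-1)^{|S|}$, and $n=k(E\cap I)-k(S)$. So the coefficient is
$$
\sum_{S\subseteq E}(-1)^{|S|}\big(k(E\cap I)-N-k(S)\big)_+
$$
if $k(E\cap I)=k(E\cap J)$, and zero otherwise. The exponential factor supplies
the partial matchings.

Multiply by $\prod N^{-1}\wh f_i(k_i/N)$ and sum over the $k_i$. We obtain
Riemann sums for \eqref{limit}. The left side of the identity carries the sign
$(-1)^r$, so summing over $I,J$ gives the limit in Theorem~\ref{t:moments}.
\end{proof}

\begin{cor}
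Assume \eqref{Z}. If $f$ is admissible and $\supp\wh f\subset(-8/7,8/7)$, the
variance of $W_f$ tends to
$$
\sigma(f)^2=\int_{-\infty}^\infty\min(1,|u|)\wh f(u)^2\,du .
$$
\end{cor}

\begin{proof}
For $|I|=|J|=1$, \eqref{limit} equals
$\int_0^\infty(u-(u-1)_+)\wh f(u)^2\,du$. It vanishes if $I$ or $J$ is empty.
\end{proof}

\section{Applications: non-normality and small first zeros}\label{s:appl}

\subsection{The first non-Gaussian moment}

\begin{thm}
Assume \eqref{Z}. Let $f\ne0$ be admissible, put $\alpha=\max\supp\wh f$, and
suppose that $(k-1)\alpha\le1<k\alpha<8/7$ for an integer $k\ge2$. Then
$$
\lim_{Q\to\infty}\ave{\big(W_f-\wh f(0)\big)^{2k}}
=\frac{(2k)!}{2^kk!}\sigma(f)^{2k}
-\binom{2k}k\int_1^\infty(u-1)\,\wh{f^k}(u)^2\,du ,
$$
and the integral is positive. Consequently $W_f$ does not converge to a normal
distribution along any sequence of $Q$. A suitable $k$ exists whenever
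$\alpha<1/7$.
\end{thm}

\begin{proof}
The perfect matchings in Theorem~\ref{t:moments} give the Gaussian term. For
non-empty $E$, the integrand of $C(E)$ vanishes unless
$u(E\cap I)=u(E\cap J)>1$. As $(k-1)\alpha\le1$, this forces $|I|=|J|=k$ and
$E=I\cup J$. For the same reason only $S=\emptyset$ contributes, and
$\Phi_I(u)=\wh{f^k}(u)$ for $u>1$. This proves the formula. By Titchmarsh's
convolution theorem the support of $\wh{f^k}$ reaches $k\alpha>1$, so the
integral is positive.

Since $(k+1)\alpha<2$, the moment of order $2k+2$ is bounded, by
\eqref{apriori}. So any limiting distribution has the limiting moments of
order up to $2k$, and cannot be normal. If $\alpha<1/7$, take
$k=\lfloor1/\alpha\rfloor+1$.
\end{proof}

\subsection{Zeros at and near the central point}

\begin{cor}
Assume GRH. Then $\liminf_Q\ave{1_{L(1/2,\chi)\ne0}}\ge9/16$. For every
$\beta>7/32$, a positive proportion of the characters have a zero with
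$|x_{\chi,j}|<\beta$.
\end{cor}

\begin{proof}
Let $g$ be admissible with $\supp\wh g\subset(-8/7,8/7)$. First apply
Theorem~\ref{t:mean} to $f=g^2$. The proportion of characters with a central
zero is at most $\int g^2/g(0)^2+o(1)$. This ratio tends to $7/16$ as $\wh g$
approaches the indicator function of the interval.

Next, following \cite[\S8]{HR}, take $f(x)=(x^2-\beta^2)g(x)^2$. Let $\wh g$
approach $\cos(7\pi u/16)1_{|u|\le8/7}$ in the Sobolev space $H^1$. Then
$\int x^2g^2/\int g^2\to(7/32)^2$, so we can arrange that $\int f<0$. Choose an
admissible $f_0\ge\max(-f,0)$ with $\supp\wh f_0\subset(-1,1)$. Let
$\mathcal E$ be the set of characters with a scaled zero in $(-\beta,\beta)$.
Then $-W_f\le1_{\mathcal E}W_{f_0}$, and hence
$$
1\ll\ave{-W_f}^2\le\ave{1_{\mathcal E}}\ave{W_{f_0}^2}\ll\ave{1_{\mathcal E}},
$$
by Theorem~\ref{t:mean} and \eqref{apriori}.
\end{proof}

\end{document}
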